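\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\Sq}{{\mathcal S}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\wh}[1]{{\widehat{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema*}{Theorem A}
\newtheorem*{theoremb*}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz transforms and Wolff potentials]{Riesz transforms, square functions and Wolff potentials in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

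\begin{abstract}
Let $0<s<d$ be non-integer with $\min(s,d-s)<11$. We show that, for every finite measure $\mu$ in $\R^d$ with growth $s$, the squared $L^2(\mu)$-norm of the $s$-Riesz transform of $\mu$ is comparable to the Wolff energy
$$\iint_0^\infty\left(\frac{\mu(B(x,r))}{r^s}\right)^2\frac{dr}r\,d\mu(x).$$
This proves the Mateu--Prat--Verdera conjecture for all $d\le22$, and for $s<11$ or $s>d-11$ in every dimension. It was known for $s<1$ and for $s>d-1$. For integers $s\ge2$ with $\min(s,d-s)\le11$ we characterize, by means of $\beta$-numbers, the non-atomic measures with bounded Riesz transform. The proofs rest on a sum of squares formula for the $L^2(\mu)$-norm of the Riesz transform.
\end{abstract}

\maketitle

\section{Introduction}

Fix $0<s<d$. For a Radon measure $\mu$ in $\R^d$ and an open ball $B(x,r)$, write
$$\theta^s_\mu(B(x,r))=\frac{\mu(B(x,r))}{r^s},\qquad
\Delta^s_\mu(x,r)=\theta^s_\mu(B(x,r))-\theta^s_\mu(B(x,2r)).$$
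We say that $\mu$ has growth $s$ if $c_\mu:=\sup_{x,r}\theta^s_\mu(B(x,r))$ is finite. The Wolff energy of $\mu$ is
$$\EE_s(\mu)=\int\dot W^\mu_{\frac23(d-s),\frac32}\,d\mu=\iint_0^\infty\theta^s_\mu(B(x,r))^2\,\frac{dr}r\,d\mu(x).$$
With $K^s(x)=x/|x|^{1+s}$, the $s$-Riesz transform of $\mu$ and its truncations are
$$R^s\mu(x)=\int K^s(y-x)\,d\mu(y),\qquad R^s_\ve\mu(x)=\int_{|y-x|>\ve}K^s(y-x)\,d\mu(y).$$

Chousionis, Prat and Tolsa proved that, for non-integer $s$, the cancellation in $\Delta^s_\mu$ brings no gain on average.

\begin{theorema*}[{\cite[Theorem 1.1]{CPT}}]
If $0<s<d$ is non-integer, then every Radon measure $\mu$ in $\R^d$ satisfies
$$\iint_0^\infty\Delta^s_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\approx\EE_s(\mu),$$
with constants depending only on $d$ and $s$.
\end{theorema*}

They presented this as a step towards the same statement for the Riesz transform, in which different scales may also cancel each other. That statement, formulated in \cite[(1.3)]{CPT}, is the norm form of the Mateu--Prat--Verdera conjecture. Our main result adds the Riesz transform to the comparison in Theorem A.

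\begin{theorem}\label{main}
Let $0<s<d$ be non-integer, with $\min(s,d-s)<11$. Then every finite Radon measure $\mu$ in $\R^d$ with growth $s$ satisfies
\begin{equation}\label{eqmain}
\sup_{\ve>0}\int|R^s_\ve\mu|^2\,d\mu\approx\iint_0^\infty\Delta^s_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\approx\EE_s(\mu),
\end{equation}
with constants depending only on $d$ and $s$. In particular, if $d\le22$, then \eqref{eqmain} holds for all non-integer $s\in(0,d)$.
\end{theorem}

The new assertion is the lower bound for the Riesz transform. The upper bound
\begin{equation}\label{upper}
\sup_{\ve>0}\int|R^s_\ve\mu|^2\,d\mu\lesssim\EE_s(\mu)
\end{equation}
holds for all $0<s<d$ by \cite{ENV1}. Mateu, Prat and Verdera \cite{MPV} proved the lower bound for $0<s<1$. For $d-1<s<d$, after the work in \cite{ENV2}, \cite{JNV} and \cite{JN}, Jaye, Nazarov, Reguera and Tolsa \cite{JNRT} characterized the measures with bounded Riesz transform by the Wolff energy. These papers use a maximum principle which is not available for $s<d-1$, see \cite{EN}. For $1<s<d-1$, the known results need a positive lower density \cite{Vi}, a Cantor type structure \cite{RT}, the existence of principal values \cite{RdVT}, or a square function in place of the Riesz transform \cite{MV}, \cite{JNT}. To our knowledge, the conjecture was open for every such $s$, already for $1<s<2$ in $\R^3$.

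Our argument also applies when $s$ is an integer. Then the Wolff energy has to be replaced by the Jones energy
$$\JJ_s(\mu)=\iint_0^\infty\beta_2^\mu(B(x,r))^2\,\theta^s_\mu(B(x,r))\,\frac{dr}r\,d\mu(x),$$
where $\beta_2^\mu(B(x,r))^2$ is the infimum of $r^{-s-2}\int_{B(x,r)}\dist(y,L)^2\,d\mu(y)$ over all affine $s$-planes $L$.

\begin{theorem}\label{integer}
Let $2\le s<d$ be an integer with $\min(s,d-s)\le11$. Then every finite Radon measure $\mu$ in $\R^d$ with growth $s$ satisfies
$$\JJ_s(\mu)\lesssim\sup_{\ve>0}\int|R^s_\ve\mu|^2\,d\mu+c_\mu^2\,\mu(\R^d).$$
\end{theorem}

This estimate is due to Azzam and Tolsa \cite{AT} for $s=1$ in the plane, and to D\k{a}browski and Tolsa \cite{DT} for $s=d-1$. For Ahlfors--David regular measures it corresponds to the David--Semmes problem. That problem was solved in \cite{MMV} for $s=1$ and in \cite{NTV} for $s=d-1$, and a solution for all the other integers is announced in the recent preprint \cite{OAI}. Theorem \ref{integer} needs no lower regularity, and its proof does not use these works.

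Let us describe the idea. The integral $\int|R^s\mu|^2d\mu$ is a triple integral of $K^s(x-z)\cdot K^s(y-z)$, so it depends only on the sum of this kernel over the three choices of the vertex $z$ in a triangle. For $s\le1$ this sum is non-negative. This is the symmetrization method of Melnikov \cite{Me}, on which \cite{MPV} is based. For $s>1$ the sum changes sign, see \cite{Fa}. We look instead for a second kernel which has the same symmetrization and is \emph{positive definite} in $x,y$ for fixed $z$. For example, when $s=3$ and $z=0$, one such kernel is
$$\frac{x\cdot y}{|x|^4|y|^4}\,(x\cdot\nabla_x)(y\cdot\nabla_y)\log\frac1{|x-y|}.$$
The original kernel has rank $d$. The kernel that we construct has infinite rank, and it dominates the smooth square functions centered at $z$. From there Theorem A leads to the Wolff energy.

Positive definiteness is checked by expanding in powers of $x\cdot y$, as in Schoenberg \cite{Sch}, and taking Mellin transforms in the radial variables. Symmetrized positive definite three-point kernels are familiar from the semidefinite programming bounds of Bachoc and Vallentin \cite{BV}. There is also an analogy with the weighted positivity of powers of the Laplacian, studied by Maz'ya and by Eilertsen \cite{Ei}, which holds only for some orders.

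We do not settle the conjecture for $11<s<d-11$. The number $11$ comes from an explicit polynomial identity, and we do not claim that it is the limit of the method. However, a dimension-free formula of our type cannot exist for large $s$.

In Section \ref{secwolff} we reduce Theorem \ref{main} to a square function estimate, which is proved in Section \ref{secsos}. Section \ref{secint} contains the proof of Theorem \ref{integer} and the applications to singular integral operators and capacities. The obstruction for large $s$ is given in Section \ref{secobs}.

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Unless we say otherwise, constants depend only on $d$, $s$ and fixed auxiliary functions.

\section{Riesz transforms and Wolff potentials}\label{secwolff}

We call a Schwartz function $\psi$ on $\R^d$ \emph{$s$-admissible} if it is of one of the following types:
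\begin{itemize}
\item type $0$: $\psi(x)=u(|x|)$ is scalar and $\int\psi(x)|x|^{s-d}\,dx=0$;
\item type $1$: $\psi(x)=u(|x|)\,x/|x|$ takes values in $\C^d$.
\end{itemize}
For such $\psi$ we put
$$T_\psi\mu(x,r)=\frac1{r^s}\int\psi\Bigl(\frac{y-x}r\Bigr)d\mu(y),\qquad
\Sq_\psi(\mu)=\iint_0^\infty|T_\psi\mu(x,r)|^2\,\frac{dr}r\,d\mu(x).$$
A measure is called \emph{smooth} if it has a non-negative density in $C_c^\infty(\R^d)$. Both theorems will be deduced from the next estimate, in which $s$ may be an integer.

\begin{propo}\label{key}
Suppose that $1<\min(s,d-s)\le11$ and that $\psi$ is $s$-admissible. Then every smooth measure $\mu$ in $\R^d$ satisfies
$$\Sq_\psi(\mu)\le C(d,s,\psi)\int|R^s\mu|^2\,d\mu.$$
\end{propo}

To pass to general measures we use a standard regularization.

\begin{lemma}\label{approx}
Let $\mu$ be a finite Radon measure with growth $s$. There are smooth measures $\mu_\ve$, converging to $\mu$ against bounded continuous functions as $\ve\to0$, such that
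$$\|R^s\mu_\ve\|_{L^2(\mu_\ve)}\le\|R^s_\ve\mu\|_{L^2(\mu)}+e(\ve),\qquad
\limsup_{\ve\to0}e(\ve)\lesssim c_\mu\,\mu(\R^d)^{1/2}.$$
If $\EE_s(\mu)<\infty$, then $e(\ve)\to0$. Moreover,
$$\EE_s(\mu)\le\liminf_{\ve\to0}\EE_s(\mu_\ve),\qquad\Sq_\psi(\mu)\le\liminf_{\ve\to0}\Sq_\psi(\mu_\ve).$$
\end{lemma}

\begin{proof}
Let $\mu'$ be the restriction of $\mu$ to a ball whose complement has measure at most $\ve^{s+1}$, so that $|R^s_\ve\mu-R^s_\ve\mu'|\le\ve$. Fix a smooth probability density $\phi$ supported in $B(0,1/4)$, and set $\phi_\ve=\ve^{-d}\phi(\cdot/\ve)$ and $\mu_\ve=\phi_\ve*\mu'$. Then $\mu_\ve\to\mu$. Let $|x'-x|\le\ve/4$. Using $|K^s|*\phi_\ve\lesssim\ve^{-s}$ for $|y-x|\le\ve$, and the mean value theorem for $|y-x|>\ve$, we get
$$|R^s\mu_\ve(x')-R^s_\ve\mu'(x)|\lesssim\int\frac{\ve\,d\mu(y)}{(\ve+|x-y|)^{s+1}}\lesssim\int_\ve^\infty\theta^s_\mu(B(x,r))\,\frac{\ve\,dr}{r^2}.$$
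Since $\ve\,dr/r^2$ is a probability measure on $(\ve,\infty)$, the first inequality holds with
$$e(\ve)=\ve\,\mu(\R^d)^{1/2}+C\left(\iint_\ve^\infty\theta^s_\mu(B(x,r))^2\,\frac\ve r\,\frac{dr}r\,d\mu(x)\right)^{1/2}.$$
The double integral is at most $c_\mu^2\mu(\R^d)$. If $\EE_s(\mu)<\infty$, it tends to $0$ by dominated convergence.

For fixed $r$, the integral $\int\mu(B(x,r))^2d\mu(x)$ is the $\mu\times\mu\times\mu$ measure of an open set, and $\int|T_\psi\mu(x,r)|^2d\mu(x)$ is the integral of a bounded continuous function against $\mu\times\mu\times\mu$. Both are lower semicontinuous in $\mu$, and Fatou's lemma gives the last two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem A and \eqref{upper}, we only have to show that
\begin{equation}\label{lower}
\EE_s(\mu)\lesssim\sup_{\ve>0}\int|R^s_\ve\mu|^2\,d\mu.
\end{equation}
For $s<1$ this is proved in \cite{MPV}. If $s>1$ and $s>d-1$, we regard $\mu$ as a measure in $\R^{d+1}$, which changes neither side. So we may assume that $1<\min(s,d-s)<11$.

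Suppose first that $\mu$ is smooth, so that $\EE_s(\mu)<\infty$. Given $\eta>0$, take a smooth radial $\vphi$ with $\chi_{B(0,1)}\le\vphi\le\chi_{B(0,1+\eta)}$. Then $\psi=\vphi-2^{-s}\vphi(\cdot/2)$ is $s$-admissible, and
$$|\Delta^s_\mu(x,r)-T_\psi\mu(x,r)|\le D(x,r)+D(x,2r),$$
where $D(x,r)=r^{-s}\bigl(\mu(B(x,(1+\eta)r))-\mu(B(x,r))\bigr)$. As $(X-Y)^2\le X^2-Y^2$ for $X\ge Y\ge0$, a change of variables gives
$$\iint_0^\infty D(x,r)^2\,\frac{dr}r\,d\mu(x)\le\bigl((1+\eta)^{2s}-1\bigr)\EE_s(\mu).$$
Thus, by Theorem A,
$$c(d,s)\,\EE_s(\mu)\le2\,\Sq_\psi(\mu)+8\bigl((1+\eta)^{2s}-1\bigr)\EE_s(\mu).$$
We fix $\eta=\eta(d,s)$ so small that the last term can be absorbed. Proposition \ref{key} then yields
\begin{equation}\label{smoothcase}
\EE_s(\mu)\lesssim\int|R^s\mu|^2\,d\mu\qquad\text{for all smooth }\mu.
\end{equation}

Now let $\mu$ be as in the theorem, with the right side of \eqref{lower} finite. Apply \eqref{smoothcase} to the measures $\mu_\ve$ of Lemma \ref{approx} and let $\ve\to0$. We obtain
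$$\EE_s(\mu)\lesssim\sup_{\ve>0}\int|R^s_\ve\mu|^2\,d\mu+\limsup_{\ve\to0}e(\ve)^2<\infty.$$
Since the Wolff energy is finite, $e(\ve)\to0$, and \eqref{lower} follows.
\end{proof}

\section{A sum of squares formula}\label{secsos}

In this section we prove Proposition \ref{key}. We assume throughout that
$$1<s_*:=\min(s,d-s)\le11.$$
First we construct a suitable kernel for $s=11$. Then we transfer it to $s<11$ by means of Gaussians, and to $d-s\le11$ by the Fourier transform.

\subsection{The kernel for $s=11$}
Let $a,b,q$ be variables, and put $w=a+b-q$ and $p=ab$. One should think of $a=|x|^2$, $b=|y|^2$ and $q=|x-y|^2$, so that $w=2x\cdot y$. Set
\begin{gather*}
h_1=w,\qquad h_2=2p-w^2,\qquad h_3=\tfrac72w^3,\\
h_4=4w^4-8w^2p+2p^2,\qquad h_5=w^5-\tfrac72w^3p+4wp^2,
\end{gather*}
and
$$F(a,b,q)=\frac1{p^6}\sum_{m=1}^5h_m\,\frac{(a+b)q-m(a-b)^2}{q^{m+1}},\qquad F_0(a,b,q)=\frac w{p^6}.$$
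Both functions are symmetric in $a,b$ and homogeneous of degree $-11$. The second one corresponds to $2K^{11}(x)\cdot K^{11}(y)$.

\begin{lemma}\label{identity}
The sum of $F-10F_0$ over the cyclic permutations of $(a,b,q)$ is zero.
\end{lemma}

\begin{proof}
The function
$$\Pi(a,b,q)=(abq)^6F=\sum_{m=1}^5q^{5-m}h_m\bigl((a+b)q-m(a-b)^2\bigr)$$
is a form of degree $7$. Let $\Xi$ be the cyclic sum of $\Pi-10wq^6$. It is a symmetric form of degree $7$, and we have to show that it vanishes. Substitution gives
\begin{align*}
\Pi(1,1,t)&=24t-16t^2-18t^3+15t^4+10t^5-5t^6,\\
2\,\Pi(1,t,1)&=-4t+16t^2+18t^3-15t^4-10t^5+25t^6-10t^7.
\end{align*}
These add up to $10\bigl((2-t)t^6+2t\bigr)$, so $\Xi(1,1,t)=0$. A symmetric polynomial which vanishes for $a=b$ is divisible by $(a-b)^2$. Hence
$$\Xi=c\,(a+b+q)(a-b)^2(b-q)^2(q-a)^2.$$
Finally, $\Pi(2,1,0)=-510$, $\Pi(2,0,1)=-105$ and $\Pi(1,0,2)=-15$. So $\Xi(2,1,0)=-630-10(0+1-64)=0$, and $c=0$.
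\end{proof}

By homogeneity, there are even functions $k_j$ such that
\begin{equation}\label{defk}
F(a,b,a+b-w)=\sum_{j\ge0}\frac{w^j}{j!}\,(ab)^{-\frac{11+j}2}\,k_j\Bigl(\frac12\log\frac ab\Bigr)
\end{equation}
for $a,b>0$ and $|w|<a+b$. We write $\wh k_j(\tau)=\int_\R k_j(\sigma)e^{-i\tau\sigma}d\sigma$ and
$$H_j(\tau)=\wh k_j(\tau)\,\Bigl|\Gamma\Bigl(\frac{11+j+i\tau}2\Bigr)\Bigr|^{-2}.$$

\begin{lemma}\label{positive}
Each $k_j$ is a Schwartz function. For all $j\ge0$ and $\tau\in\R$,
$$H_j(\tau)\gtrsim\frac{\tau^2}{(1+j+|\tau|)^{12}},\qquad H_1(\tau)\gtrsim\frac1{(1+|\tau|)^{10}}.$$
\end{lemma}

\begin{proof}
Take $a=e^\sigma$, $b=e^{-\sigma}$, and let $S=2\cosh\sigma$. Then $p=1$, $a-b=S'$ and $q=S-w$. Differentiating with $w$ fixed, we have
\begin{equation}\label{expand}
\frac{(a+b)q-m(a-b)^2}{q^{m+1}}=\partial_\sigma\frac{S'}{(S-w)^m}=\frac1{(m-1)!}\sum_{l\ge0}\frac{w^l}{l!}\,\phi_{m+l}(\sigma),
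\end{equation}
where $\phi_n=\Gamma(n)(S'S^{-n})'$. Notice that $\phi_1=4S^{-2}$ and $\phi_n=-\Gamma(n-1)(S^{1-n})''$ for $n\ge2$. So the $\phi_n$ are Schwartz functions. The Beta integral
$$\int_\R S^{-\lambda}e^{-i\tau\sigma}\,d\sigma=\frac1{2\Gamma(\lambda)}\Bigl|\Gamma\Bigl(\frac{\lambda+i\tau}2\Bigr)\Bigr|^2,\qquad\lambda>0,$$
shows that
\begin{equation}\label{phihat}
\wh\phi_n(\tau)=\frac{\tau^2}2\Bigl|\Gamma\Bigl(\frac{n-1+i\tau}2\Bigr)\Bigr|^2,\qquad n\ge1,\ \tau\ne0.
\end{equation}

Write $[j]_l=j(j-1)\cdots(j-l+1)$. By \eqref{expand}, a monomial $w^{m-2n}p^n$ in $h_m$ contributes $[j]_{m-2n}\,\phi_{j+2n}/(m-1)!$ to $k_j$. Therefore
$$24k_j=u_j\phi_j+\bigl(48-32[j]_2-\tfrac72[j]_3\bigr)\phi_{j+2}+(4j+8)\phi_{j+4},$$
where
$$u_j=[j]_5+16[j]_4+42[j]_3-24[j]_2+24j=j(j^2-4)(j^2+6j-15).$$
For $j=0$ the first term is absent. Put $X=((j-1)^2+\tau^2)/4$, so that $((j+1)^2+\tau^2)/4=X+j$. From \eqref{phihat} and $\Gamma(\zeta+1)=\zeta\Gamma(\zeta)$ we get
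\begin{equation}\label{formulaH}
H_j(\tau)=\frac{\tau^2P_j(X)}{48}\prod_{l=0}^5\frac4{(j-1+2l)^2+\tau^2},
\end{equation}
with
$$P_j(X)=4(j+2)X^2-v_jX+u_j,\qquad 2v_j=7j^3+35j^2-66j-96.$$
We have
$$P_0=8X^2+48X,\qquad P_1=12X^2+60X+24,\qquad P_2=16X^2+16X.$$
For $j=n+3$ with $n\ge0$, we have $u_j>0$ and
\begin{multline*}
63(j+2)u_j-4v_j^2\\=14n^6+266n^5+1358n^4+1974n^3+2364n^2+15120n+12600>0.
\end{multline*}
Hence $v_jX\le u_j+v_j^2X^2/(4u_j)\le u_j+\frac{63}{16}(j+2)X^2$, and so $P_j(X)\ge(j+2)X^2/16$. Since $X\ge1/4$ when $j\ne1$, we conclude that $P_j(X)\gtrsim1$ for all $j$ and $\tau$. Both bounds now follow from \eqref{formulaH}. For $j=1$ the factor with $l=0$ cancels $\tau^2$, and the bound at $\tau=0$ holds by continuity.
\end{proof}

\subsection{Symmetrization for general $s$}
For $\omega=(\alpha,\beta,\gamma)\in[0,\infty)^3$, let $\omega_1\ge\omega_2\ge\omega_3$ be its coordinates in decreasing order, and put
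$$A=\alpha+\gamma,\qquad B=\beta+\gamma,\qquad\delta=\alpha\beta+\beta\gamma+\gamma\alpha=AB-\gamma^2.$$
Notice that $\delta\approx\omega_1\omega_2$. Let $\Omega$ be the set of $\omega\in[0,\infty)^3$ with $\delta>0$, and let
$$g(t)=t^{-11/2}\min(t,1/t)^{s_*/2}.$$
This function is non-increasing because $s_*\le11$, and $g(t/2)\lesssim g(t)$. For $G\in C^1(\Omega)$ we set
$$\|G\|=\sup_{\omega\in\Omega}\frac{|G(\omega)|+\omega_2|\nabla G(\omega)|}{g(\omega_1)\,g(\omega_2)}.$$

Let $\VV$ be the span of the monomials $a^{-k}b^{-l}q^{-m}$, where $k,l,m\le6$ are integers with $k+l+m=11$. It contains $F$ and $F_0$. In such a monomial at most one of $k,l,m$ is non-positive, and then it equals $0$ or $-1$. For a function $\phi$ on $[0,\infty)$ define
$$I_k\phi=\int_0^\infty\frac{t^{k-1}}{(k-1)!}\,\phi(t)\,dt\quad(k\ge1),\qquad I_0\phi=\phi(0),\qquad I_{-1}\phi=-\phi'(0).$$
In all cases $I_k(e^{-at})=a^{-k}$. We define $\langle a^{-k}b^{-l}q^{-m},G\rangle$ by applying $I_k$, $I_l$, $I_m$ to $G$ in the variables $\alpha$, $\beta$, $\gamma$ respectively, starting with the non-positive index if there is one. By linearity this defines $\langle E,G\rangle$ for $E\in\VV$.

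If $\|G\|<\infty$, these integrals converge absolutely. Indeed, consider a region where the order of the variables is fixed, and say that the largest one has index $k$. After integrating or evaluating in the smallest variable, we are left with at most
\begin{multline*}
C\|G\|\iint_{\omega_2\le\omega_1}\omega_1^k\,\omega_2^{11-k}g(\omega_1)g(\omega_2)\,\frac{d\omega_1d\omega_2}{\omega_1\omega_2}\\
\le C\|G\|\iint\Bigl(\frac{\omega_1}{\omega_2}\Bigr)^{1/2}\prod_{n=1}^2\min(\omega_n,1/\omega_n)^{s_*/2}\,\frac{d\omega_1d\omega_2}{\omega_1\omega_2},
\end{multline*}
which is finite because $s_*>1$. So the pairing has the following properties.
\begin{itemize}
\item[(i)] $|\langle E,G\rangle|\le C_E\|G\|$. If $\sup_n\|G_n\|<\infty$, and $G_n\to G$ and $\nabla G_n\to\nabla G$ pointwise, then $\langle E,G_n\rangle\to\langle E,G\rangle$.
\item[(ii)] $\langle E,G\rangle$ does not change if the same permutation is applied to the variables of $E$ and of $G$.
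\item[(iii)] $\langle E,G\rangle$ depends on $G$ only through $G^\sharp(\omega)=\int_0^\infty t^{11}G(t\omega)\,\frac{dt}t$. This is seen in polar coordinates, using $k+l+m=11$.
\end{itemize}

Given a complex Schwartz function $f$ on $\R^d$, we define
$$G^s_f(\alpha,\beta,\gamma)=\delta^{\frac{s-11}2}\iint e^{-\alpha|x|^2-\beta|y|^2-\gamma|x-y|^2}f(x)\overline{f(y)}\,dx\,dy.$$
In the variables $A,B,\gamma$ this is the function
$$\wt G(A,B,\gamma)=(AB-\gamma^2)^{\frac{s-11}2}\iint e^{-A|x|^2-B|y|^2+2\gamma x\cdot y}f(x)\overline{f(y)}\,dx\,dy.$$
For $0\le\rho\le1$ we also set $G^s_{f,\rho}(\alpha,\beta,\gamma)=\wt G(A,B,\rho\gamma)$.

\begin{lemma}\label{bounded}
The norms $\|G^s_{f,\rho}\|$, $0\le\rho\le1$, are bounded in terms of $d$, $s$ and $\sup_x(1+|x|^2)^{2d}|f(x)|$.
\end{lemma}

\begin{proof}
Let $\lambda_1\ge\lambda_2$ be the eigenvalues of $\bigl(\begin{smallmatrix}A&-\rho\gamma\\-\rho\gamma&B\end{smallmatrix}\bigr)$. Then $\lambda_1\approx\omega_1$ and $\lambda_1\lambda_2\ge\delta$, so $\lambda_2\gtrsim\omega_2$. After a rotation $(x,y)\mapsto(x',y')$ of $\R^{2d}$, the exponent becomes $-\lambda_1|x'|^2-\lambda_2|y'|^2$, while $|f(x)f(y)|\le C_f(1+|x'|^2)^{-d}(1+|y'|^2)^{-d}$. Hence
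$$|G^s_{f,\rho}(\omega)|\le C_f\prod_{n=1}^2\lambda_n^{\frac{s-11}2}(1+\lambda_n)^{-\frac d2}\le C_f\,g(\lambda_1)g(\lambda_2)\le C_f\,g(\omega_1)g(\omega_2).$$
A first derivative produces a factor of size at most $C(\lambda_2^{-1}+|x'|^2+|y'|^2)$. Giving up half of the exponent, we can replace this factor by $C\lambda_2^{-1}\lesssim\omega_2^{-1}$.
\end{proof}

So we may define the quadratic form
$$\QQ_s(f)=\langle F,G^s_f\rangle.$$

\begin{lemma}\label{symm}
Let $\mu=f\,dx$ be a smooth measure, and put $f_z=f(z+\cdot)$. Then
$$\int\QQ_s(f_z)\,d\mu(z)=\frac1{720}\,\Gamma\Bigl(\frac{s+1}2\Bigr)^2\int|R^s\mu|^2\,d\mu.$$
\end{lemma}

\begin{proof}
The function
$$\int G^s_{f_z}\,d\mu(z)=\delta^{\frac{s-11}2}\iiint e^{-\alpha|x-z|^2-\beta|y-z|^2-\gamma|x-y|^2}\,d\mu(x)\,d\mu(y)\,d\mu(z)$$
is symmetric in $\alpha,\beta,\gamma$. By (ii) and Lemma \ref{identity}, its pairing with $F-10F_0$ is zero. The norms $\|G^s_{f_z}\|$ are bounded for $z$ in the support of $\mu$, so Fubini's theorem gives
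\begin{equation}\label{ten}
\int\QQ_s(f_z)\,d\mu(z)=10\int\langle F_0,G^s_{f_z}\rangle\,d\mu(z).
\end{equation}
Write $G=G^s_{f_z}$ and $F_0=a^{-5}b^{-6}+a^{-6}b^{-5}-a^{-6}b^{-6}q$. We integrate by parts in the first two terms. There are no boundary terms, since $t^5g(t)\to0$ at $0$ and at $\infty$. Thus
$$\langle F_0,G\rangle=\frac1{120^2}\int_0^\infty\!\!\int_0^\infty(\alpha\beta)^5\,(\partial_\gamma-\partial_\alpha-\partial_\beta)G(\alpha,\beta,0)\,d\alpha\,d\beta.$$
The derivative here is
$$\partial_\gamma\wt G(\alpha,\beta,0)=(\alpha\beta)^{\frac{s-11}2}\iint2\,x\cdot y\;e^{-\alpha|x|^2-\beta|y|^2}f_z(x)f_z(y)\,dx\,dy.$$
Integrating in $\alpha$ and $\beta$, we find $\langle F_0,G\rangle=2\cdot120^{-2}\,\Gamma(\frac{s+1}2)^2\,|R^s\mu(z)|^2$. Together with \eqref{ten}, this proves the lemma.
\end{proof}

\subsection{Positivity of the form $\QQ_s$}
We give $(\C^d)^{\otimes j}$ its Euclidean norm, so that $x^{\otimes j}\cdot y^{\otimes j}=(x\cdot y)^j$, and we put
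$$M_jf(\tau)=\int\Bigl(\frac x{|x|}\Bigr)^{\otimes j}\frac{f(x)}{|x|^{s+i\tau}}\,dx.$$
As usual, $(\kappa)_n=\kappa(\kappa+1)\cdots(\kappa+n-1)$ and $(\kappa)_0=1$.

\begin{lemma}\label{sos}
Suppose that $s\le11$, and let $\kappa=(11-s)/2$. For every Schwartz function $f$,
$$\QQ_s(f)=\frac1{2\pi}\sum_{j,n\ge0}\frac{(\kappa)_n}{n!}\,\frac{2^j}{j!}\int_\R H_{j+2n}(\tau)\,\Bigl|\Gamma\Bigl(\frac{s+j+i\tau}2\Bigr)\Bigr|^2\,|M_jf(\tau)|^2\,d\tau.$$
All the terms of this sum are non-negative.
\end{lemma}

\begin{proof}
The function $\wt G$ is holomorphic in $\gamma$ for $|\gamma|<\sqrt{AB}$. Its Taylor series is $\sum_J\gamma^JG_J(A,B)$, where
$$G_J(A,B)=\sum_{j+2n=J}\frac{(\kappa)_n}{n!}\,\frac{2^j}{j!}\,V_{j,n}(A)\cdot\overline{V_{j,n}(B)}$$
and
$$V_{j,n}(A)=A^{-\kappa-n}\int x^{\otimes j}e^{-A|x|^2}f(x)\,dx.$$
Let $0<t<1$. For complex $\gamma$ with $|\gamma|\le t\sqrt{AB}$, the real part of the exponent in $\wt G$ is at most $-(1-t)(A|x|^2+B|y|^2)$. Hence
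$$|\wt G|+A|\partial_A\wt G|+B|\partial_B\wt G|\le C_{f,t}\,g(A)g(B).$$
On $\Omega$ we have $\gamma<\sqrt{AB}$, $\max(A,B)\ge\omega_1$ and $\min(A,B)\ge\omega_2$. So Cauchy's estimates give $\|\gamma^JG_J\|\le C_{f,t}(1+J)t^{-J}$. Taking $t>\rho$, we infer from (i) that
\begin{equation}\label{abel}
\langle F,G^s_{f,\rho}\rangle=\sum_{J\ge0}\rho^J\langle F,\gamma^JG_J\rangle,\qquad0<\rho<1.
\end{equation}

Fix $j,n$ with $j+2n=J$. Push the measure $x^{\otimes j}f(x)\,dx$ forward by $x\mapsto|x|^2$, and convolve the result with $t^{\kappa+n-1}dt/\Gamma(\kappa+n)$ on $(0,\infty)$, omitting the convolution if $\kappa+n=0$. We get a tensor valued measure $\nu$ on $(0,\infty)$ with $V_{j,n}(A)=\int e^{-Aa}\,d\nu(a)$. By the Beta integral,
\begin{equation}\label{mellin}
\int a^{-\zeta}\,d\nu(a)=\frac{\Gamma(\zeta-\kappa-n)}{\Gamma(\zeta)}\int\frac{x^{\otimes j}f(x)}{|x|^{2(\zeta-\kappa-n)}}\,dx.
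\end{equation}
Since $1<s<d-1$, these integrals converge absolutely when $|2\operatorname{Re}\zeta-11-J|\le1$.

For $E\in\VV$ we have $\langle E,e^{-\alpha a-\beta b-\gamma q}\rangle=E(a,b,q)$. Differentiating in $q$ at $q=a+b$, we obtain
$$\langle E,\gamma^Je^{-Aa-Bb}\rangle=\bigl((-\partial_q)^JE\bigr)(a,b,a+b).$$
When $E=a^{-k}b^{-l}q^{-m}$, the integral of the absolute value of the integrand on the left is at most
$$C_J\,a^{-k}b^{-l}(a+b)^{-m-J}\le C_J'\,(ab)^{-\frac{11+J}2}\Bigl(\sqrt{a/b}+\sqrt{b/a}\Bigr),$$
because $k,l\le6$. This is integrable against $|\nu|\times|\nu|$. So we can use Fubini's theorem, and then \eqref{defk} and Fourier inversion, to get
\begin{align*}
\bigl\langle F,\gamma^JV_{j,n}(A)\cdot\overline{V_{j,n}(B)}\bigr\rangle
&=\iint(ab)^{-\frac{11+J}2}k_J\Bigl(\frac12\log\frac ab\Bigr)\,d\nu(a)\cdot d\overline\nu(b)\\
&=\frac1{2\pi}\int_\R\wh k_J(\tau)\,\Bigl|\int a^{-\frac{11+J+i\tau}2}\,d\nu(a)\Bigr|^2d\tau\\
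&=\frac1{2\pi}\int_\R H_J(\tau)\,\Bigl|\Gamma\Bigl(\frac{s+j+i\tau}2\Bigr)\Bigr|^2|M_jf(\tau)|^2\,d\tau.
\end{align*}
The last step is \eqref{mellin}. These terms are non-negative by Lemma \ref{positive}, and $(\kappa)_n\ge0$ because $s\le11$. It remains to let $\rho\to1$ in \eqref{abel}. On the left we use Lemma \ref{bounded} and (i), and on the right monotone convergence.
\end{proof}

On $\R^d$ we use the unitary Fourier transform $\wh f(\xi)=\pi^{-d/2}\int e^{-2ix\cdot\xi}f(x)\,dx$, which fixes $e^{-|x|^2}$.

\begin{lemma}\label{dual}
For every Schwartz function $f$ we have $\QQ_s(f)=\QQ_{d-s}(\wh f\,)$.
\end{lemma}

\begin{proof}
The Fourier transform in $\R^{2d}$ of $e^{-A|x|^2-B|y|^2+2\gamma x\cdot y}$ is
$$\delta^{-d/2}e^{-(B|\xi|^2+A|\eta|^2+2\gamma\xi\cdot\eta)/\delta},$$
and that of $f(x)\overline{f(y)}$ is $\wh f(\xi)\overline{\wh f(-\eta)}$. Put $\omega'=(\beta,\alpha,\gamma)$, and notice that the value of $\delta$ at the point $\omega'/\delta$ is $1/\delta$. Parseval's identity and the change $\eta\mapsto-\eta$ give
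$$G^s_f(\omega)=\delta^{-11}\,G^{d-s}_{\wh f}(\omega'/\delta).$$
Therefore, substituting $u=1/(t\delta)$,
$$(G^s_f)^\sharp(\omega)=\int_0^\infty(t\delta)^{-11}\,G^{d-s}_{\wh f}\Bigl(\frac{\omega'}{t\delta}\Bigr)\frac{dt}t=\bigl(G^{d-s}_{\wh f}\bigr)^\sharp(\omega').$$
As $F$ is symmetric in $a$ and $b$, the lemma follows from (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{symm}, it suffices to show that every Schwartz function $f$ satisfies
\begin{equation}\label{pointwise}
\int_0^\infty\Bigl|\frac1{r^s}\int\psi\Bigl(\frac xr\Bigr)f(x)\,dx\Bigr|^2\frac{dr}r\le C(d,s,\psi)\,\QQ_s(f).
\end{equation}

Assume first that $s\le11$. Let $\ell\in\{0,1\}$ be the type of $\psi$, so that $\psi(x)=u(|x|)(x/|x|)^{\otimes\ell}$. By Plancherel's theorem in the variable $\log r$, the left side of \eqref{pointwise} equals
$$\frac1{2\pi}\int_\R|\wt u(\tau)|^2\,|M_\ell f(\tau)|^2\,d\tau,\qquad\text{where }\ \wt u(\tau)=\int_0^\infty u(t)\,t^{s+i\tau}\,\frac{dt}t.$$
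The function $\wt u$ belongs to the Schwartz class, and $\wt u(0)=0$ if $\ell=0$. So it is enough to find $N=N(d,s)$ such that
\begin{equation}\label{poly}
\QQ_s(f)\gtrsim\int_\R\frac{|\tau|^{2-2\ell}}{(1+|\tau|)^N}\,|M_\ell f(\tau)|^2\,d\tau.
\end{equation}

For each $\tau$ we keep just one term in Lemma \ref{sos}. We take $n=0$ and the least $j\ge\max(1,\tau^2)$ with the parity of $\ell$. Then $j\le3+\tau^2$, and $j=1$ if $\ell=1$ and $|\tau|\le1$. By Lemma \ref{positive},
$$H_j(\tau)\gtrsim|\tau|^{2-2\ell}(1+|\tau|)^{-24}.$$
The product formula for the Gamma function and Stirling's formula give
$$\frac{2^j}{j!}\Bigl|\Gamma\Bigl(\frac{s+j+i\tau}2\Bigr)\Bigr|^2=\frac{2^j}{j!}\,\Gamma\Bigl(\frac{s+j}2\Bigr)^2\prod_{l\ge0}\Bigl(1+\frac{\tau^2}{(s+j+2l)^2}\Bigr)^{-1}\gtrsim j^{s-3/2}.$$
Finally, let $\sigma$ be the normalized surface measure on the unit sphere. For every unit vector $v$,
$$\int(v\cdot e)^j\,e^{\otimes\ell}\,d\sigma(e)=c_j\,v^{\otimes\ell},\qquad c_j=\int e_1^{j+\ell}\,d\sigma(e)\gtrsim j^{-(d-1)/2},$$
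since $j+\ell$ is even. Thus $c_jM_\ell f(\tau)=\int\bigl(M_jf(\tau)\cdot e^{\otimes j}\bigr)e^{\otimes\ell}\,d\sigma(e)$, and so $|M_jf(\tau)|\ge c_j|M_\ell f(\tau)|$. These three bounds prove \eqref{poly}.

If $s>11$, then $d-s\le11$. The function $\psi^*(\xi)=\wh\psi(-\xi)$ is $(d-s)$-admissible, because the Fourier transform commutes with orthogonal maps and takes $|x|^{s-d}$ to a multiple of $|\xi|^{-s}$. Moreover,
$$\frac1{r^s}\int\psi\Bigl(\frac xr\Bigr)f(x)\,dx=r^{d-s}\int\psi^*(r\xi)\wh f(\xi)\,d\xi.$$
Changing $r$ to $1/r$ and using the first case, we bound the left side of \eqref{pointwise} by $C\,\QQ_{d-s}(\wh f\,)$. By Lemma \ref{dual}, this is $C\,\QQ_s(f)$.
\end{proof}

\section{The integer case, singular integrals and capacities}\label{secint}

Fix a non-increasing $\vphi\in C^\infty([0,\infty))$ which equals $1$ on $[0,1]$ and is supported in $[0,2)$. Let $\psi(x)=x\,\vphi(|x|)$, an admissible function of type $1$. For integer $s$, the role of Theorem A is played by the following result of Jaye, Nazarov and Tolsa. It is \cite[Theorem 3.2]{JNT}, combined with the comparisons between dyadic sums and integrals in Sections 2.4 and 3.1 of that paper.

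\begin{theoremb*}
If $0<s<d$ is an integer and $\mu$ is a finite Radon measure in $\R^d$ with growth $s$, then $\JJ_s(\mu)\le C\,\Sq_\psi(\mu)$, with $C$ independent of $\mu$.
\end{theoremb*}

\begin{proof}[Proof of Theorem \ref{integer}]
If $s<d-1$, Proposition \ref{key} and Lemma \ref{approx} give
$$\Sq_\psi(\mu)\lesssim\sup_{\ve>0}\int|R^s_\ve\mu|^2\,d\mu+c_\mu^2\,\mu(\R^d).$$
If $s=d-1$, we get the same inequality by regarding $\mu$ as a measure in $\R^{d+1}$. Now apply Theorem B.
\end{proof}

A singular integral operator is said to be bounded in $L^2(\mu)$ if its truncations are uniformly bounded. The next corollary shows that, in our range, the Riesz transform alone controls all the operators with smooth odd kernels.

\begin{coro}
Let $1<s<d$ with $\min(s,d-s)\le11$, and let $\mu$ be a Radon measure in $\R^d$ without atoms. The following are equivalent.
\begin{enumerate}
\item[(a)] The operator $f\mapsto R^s(f\mu)$ is bounded in $L^2(\mu)$.
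\item[(b)] The operator $f\mapsto K*(f\mu)$ is bounded in $L^2(\mu)$ for every odd kernel $K\in C^\infty(\R^d\setminus\{0\})$ such that $|\nabla^jK(x)|\le C_j|x|^{-s-j}$ for all $j\ge0$.
\item[(c)] Either $s$ is non-integer and $\EE_s(\mu|_Q)\le C\mu(Q)$ for all cubes $Q$, or $s$ is an integer, $\mu$ has growth $s$ and $\JJ_s(\mu|_Q)\le C\mu(Q)$ for all cubes $Q$.
\end{enumerate}
\end{coro}

\begin{proof}
The equivalence of (b) and (c) is in \cite[Theorem 1.3]{JNT}, and (b) contains (a). If (a) holds, then $\mu$ has growth $s$ by a lemma of David, see \cite[Section 3]{JNRT}. Also, $\int_Q|R^s_\ve(\mu|_Q)|^2d\mu\le C\mu(Q)$ for all $\ve$ and $Q$. So (c) follows from Theorem \ref{main} or Theorem \ref{integer}, applied to $\mu|_Q$.
\end{proof}

For a compact set $E\subset\R^d$, the Calder\'on--Zygmund capacity $\gamma_{s,+}(E)$ is the supremum of $\mu(E)$ over the measures $\mu$ supported on $E$ with $c_\mu\le1$ and $\sup_\ve|R^s_\ve\mu|\le1$ on $\R^d$. By Wolff's theorem \cite[Theorem 4.5.4]{AH}, the Riesz capacity of nonlinear potential theory satisfies
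\begin{equation}\label{cap}
\dot C_{\frac23(d-s),\frac32}(E)\approx\sup_\mu\frac{\mu(E)^{3/2}}{\EE_s(\mu)^{1/2}},
\end{equation}
where $\mu$ runs over the non-zero measures supported on $E$.

\begin{coro}
If $0<s<d$ is non-integer and $\min(s,d-s)<11$, then
$$\gamma_{s,+}(E)\approx\dot C_{\frac23(d-s),\frac32}(E)\qquad\text{for all compact }E\subset\R^d.$$
\end{coro}

\begin{proof}
The inequality $\gtrsim$ is proved in \cite{ENV1} for all $0<s<d$. If $\mu$ is as in the definition of $\gamma_{s,+}(E)$, then $\EE_s(\mu)\lesssim\mu(E)$ by Theorem \ref{main}. Hence \eqref{cap} gives $\mu(E)\lesssim\dot C_{\frac23(d-s),\frac32}(E)$.
\end{proof}

\section{An obstruction for large $s$}\label{secobs}

For real $f$, the square $|M_jf(\tau)|^2$ in Lemma \ref{sos} is the quadratic form with kernel
$$Y_{j,\tau}(x,y)=\frac{(x\cdot y)^j}{(|x||y|)^{s+j}}\,\cos\Bigl(\tau\log\frac{|x|}{|y|}\Bigr),$$
and $Y_{1,0}(x,y)=K^s(x)\cdot K^s(y)$. For a triangle $T$ with vertices $x,y,z$, let $Y_{j,\tau}(T)$ be the sum of $Y_{j,\tau}(x-z,y-z)$ over the three choices of the vertex $z$. To extend our dimension-free argument to a given $s$, one would look for an inequality
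\begin{equation}\label{wish}
Y_{1,0}(T)\ge\sum_{j\ge0}\int_\R Y_{j,\tau}(T)\,dm_j(\tau),
\end{equation}
where the $m_j$ are positive measures with some mass away from $(j,\tau)=(1,0)$, and the right side converges uniformly on compact families of non-degenerate triangles. The next proposition shows that \eqref{wish} is impossible for large $s$.

\begin{propo}
If $s$ is large enough, there is a finite positive measure $\nu$ on a compact family of non-degenerate triangles such that the functions $S_j(\tau)=\int Y_{j,\tau}(T)\,d\nu(T)$ satisfy $S_1(0)=0$, and $S_j(\tau)>0$ for all $(j,\tau)\ne(1,0)$.
\end{propo}

\begin{proof}
Let $T_\sigma$ be the triangle in which two sides, of lengths $e^{\sigma/2}$ and $e^{-\sigma/2}$, form an angle with cosine $-1/20$. The third side of $T_0$ has length $\sqrt{2.1}$. So there is an absolute constant $\eta>0$ such that, for $|\sigma|\le\eta$, at each acute vertex of $T_\sigma$ the product of the two sides is at least $1.44$ and the cosine is at most $0.73$. Give $\sigma$ the probability density $\eta^{-2}(\eta-|\sigma|)_+$. Its Fourier transform $\chi$ satisfies $\chi\ge0$ and $1-\chi(\tau)\ge c\min(1,\tau^2)$, with $c$ absolute.

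Let $\nu$ be the sum of three measures:
\begin{itemize}
\item the distribution of $T_\sigma$;
\item the mass $2\cdot1.44^{-s}$ at the triangle in which two unit sides form an angle with cosine $0.73$;
\item the mass $\lambda/3$ at the unit equilateral triangle, with $\lambda>0$ to be chosen.
\end{itemize}
The contribution of the apex of the second triangle to $S_j(\tau)$ dominates, in absolute value, that of the acute vertices of the $T_\sigma$. The base of the second triangle has length $\sqrt{0.54}>1.05/1.44$, and its base angles have cosine less than $1/2$. Hence
\begin{equation}\label{Sj}
S_j(\tau)\ge(\lambda-4\cdot1.05^{-s})\,2^{-j}+(-1/20)^j\chi(\tau).
\end{equation}
In the same way, $S_1(\tau)=\lambda/2-\chi(\tau)/20+e(\tau)$, where $e$ is even and independent of $\lambda$, and $|e|+|e''|\le C\,1.05^{-s}$ with $C$ absolute. Choose $\lambda=1/10-2e(0)$. Then
$$S_1(\tau)=\frac{1-\chi(\tau)}{20}+e(\tau)-e(0).$$
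This vanishes at $0$, and for large $s$ it is positive elsewhere. Since $\lambda\to1/10$ as $s\to\infty$, for large $s$ the right side of \eqref{Sj} is positive for every $j\ne1$.
\end{proof}

The measure $\nu$ is not claimed to come from a measure in $\R^d$, so this is not a counterexample to the Mateu--Prat--Verdera conjecture. The conjecture remains open for non-integer $s$ with $11<s<d-11$.

\end{document}
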